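\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ddc}{dd^c}
\newcommand{\PSH}{{\rm PSH}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Log}{{\rm Log}}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title[Rate of convergence of Calabi--Yau potentials]{Rate of Convergence of Calabi--Yau Potentials in Maximal Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Calabi--Yau metrics; non-Archimedean Monge--Amp\`ere equation; stability; SYZ conjecture}
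\subjclass[2020]{32Q25, 32W20, 32P05, 14J32}

\begin{abstract}
We prove that, along every polarized algebraic maximal degeneration of Calabi--Yau manifolds, the potentials of the Ricci-flat metrics converge to the solution of the non-Archimedean Monge--Amp\`ere equation at a polynomial rate in $1/|\log|t||$. The exponent depends only on the dimension. The same rate follows for the metrics on any region where their potentials are uniformly smooth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Yau's theorem~\cite{Yau}, each member of a polarized family of Calabi--Yau manifolds $X_t$ carries a canonical Ricci-flat metric. Kontsevich and Soibelman~\cite{KS} proposed that, in a maximal degeneration, these metrics are governed by non-Archimedean geometry. The candidate limit is the solution of a non-Archimedean Monge--Amp\`ere equation, constructed by Boucksom, Favre and Jonsson~\cite{BFJ15}.

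Li~\cite{Li23,Li24,Li25} related this solution to the Ricci-flat metrics, proved the convergence of the potentials, and reduced the metric SYZ conjecture to a comparison property. That property has been studied for hypersurfaces~\cite{HJMM} and, through valuative independence, in general~\cite{BL,Li26}. The convergence is proved by fixing an algebraic approximation of the limit and then letting $t\to0$, which does not say how small $t$ must be for a given accuracy. To our knowledge, rates have been available only when the metric is known explicitly or by gluing, as in the work of Gross and Wilson~\cite{GW} on K3 surfaces. We obtain a rate for all algebraic maximal degenerations.

\medskip
We first describe the setting. Let $S$ be a smooth affine complex curve, and let $t$ be a regular function on $S$ with a single simple zero, denoted $0$. Let $\cX\subset\PP^r\times S$ be a smooth closed subvariety whose projection $\pi:\cX\to S$ has connected fibers of dimension $n\geq1$. We assume that the fibers $X_t$ over $S\setminus\{0\}$ are smooth, with holomorphic volume forms $\Omega_t$ depending algebraically on $t$. We assume that $\cX_0=\sum F_i$ is a reduced simple normal crossing divisor with irreducible intersections. Any polarized algebraic Calabi--Yau degeneration takes this form after a base change and after multiplying the polarization. We normalize $\Omega$ by a power of $t$ so that
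\[
{\rm div}(\Omega\wedge dt/t)+\cX_0=\sum c_iF_i,\qquad \min c_i=0.
\]
The degeneration is \emph{maximal} if some point $p$ lies on $n+1$ components with $c_i=0$. We assume this throughout, and $p$ always denotes such a point.

Put $s=|\log|t||$. Let $L=\mathcal O(1)$, with its Fubini--Study metric $h$ and curvature form $\omega$, and put $\omega_t=s^{-1}\omega|_{X_t}$. Let $\mu_t$ be the probability measure proportional to $i^{n^2}\Omega_t\wedge\overline{\Omega}_t$. The \emph{Calabi--Yau potential} $\phi_t$ is the solution of
\[
\MA_t(\phi_t):=\frac{(\omega_t+\ddc\phi_t)^n}{\int_{X_t}\omega_t^n}=\mu_t,\qquad \int_{X_t}\phi_t\,d\mu_t=0.
\]

Near each $p$ we fix algebraic coordinates with $z_0\cdots z_n=t$, scaled as in Section~\ref{sect:charts}. Let $U_t\subset X_t$ be the union of the sets $\{\max|z_i|<1\}$. Its complement has measure $O(1/s)$. The formula $\Log_t(z)=(-s^{-1}\log|z_i|)_i$ defines a map from $U_t$ to the union $\Delta$ of the simplices $\Delta_p=\{y_i\geq0,\ \sum y_i=1\}$. These are the $n$-dimensional faces of the essential skeleton in the Berkovich space $X^{\rm an}$ over $K=\C((t))$. The measures $(\Log_t)_*\mu_t$ converge to a Lebesgue measure $\mu_0$ on $\Delta$~\cite{BJ}. We let $\phi_0$ be the continuous psh function on $X^{\rm an}$ with Monge--Amp\`ere measure $\mu_0$ and $\int\phi_0\,d\mu_0=0$. Finally, set
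\[
\alpha=\frac{1}{2^{n+1}(n+3)(2n+1)},\qquad \gamma=(2n+1)\alpha .
\]

\begin{theorem}\label{thm:rate}
There is a constant $C$ such that, for all small $t\neq0$,
\begin{equation}\label{eq:L1}
\int_{U_t}|\phi_t-\phi_0\circ\Log_t|\,d\mu_t\leq \frac{C}{|\log|t||^{\gamma}}
\end{equation}
and
\begin{equation}\label{eq:upper}
\sup_{U_t}\,(\phi_t-\phi_0\circ\Log_t)\leq \frac{C}{|\log|t||^{\alpha}}.
\end{equation}
\end{theorem}

To compare $\phi_t$ with $\phi_0$ on the whole fiber one uses Fubini--Study functions, as in~\cite{Li25}. Given sections $\eta_a$ of $mL$, meromorphic at $t=0$, and real numbers $w_a$, we write
\begin{equation}\label{eq:FS}
\psi_t=\frac1m\max_a\Big(\frac{\log|\eta_a|_h}{s}+w_a\Big),\qquad
\psi_0(v)=\frac1m\max_a\big(w_a-v(\eta_a)\big).
\end{equation}
The first function lives on $X_t$ and the second on $X^{\rm an}$. Our second result is a uniform estimate.

\begin{theorem}\label{thm:uniform}
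There is a constant $C$ with the following property. For every large $m$ there are numbers $w_a$ and a basis $(\eta_a)$ of $H^0(X_K,mL)$, holomorphic over $0<|t|\leq1$ and bounded by $e^{Cm^{n+1}}$ over $|t|=1$, such that
\[
\sup_{X^{\rm an}}|\phi_0-\psi_0|\leq\frac Cm,\qquad
\sup_{X_t}|\phi_t-\psi_t|\leq\frac Cm\quad\text{whenever } s\geq m^{1/\alpha}.
\]
\end{theorem}

For the metrics themselves, we write $\omega=\ddc\chi_p$ in the chart at $p$, and we use the coordinates $\zeta_i=-s^{-1}\log z_i$, $1\leq i\leq n$, on the universal cover.

\begin{corollary}\label{cor:metric}
Let $W$ be an open subset of the interior of $\Delta_p$. Assume that, over each compact subset of $W$, the functions $\phi_t+\chi_p/s$ are bounded in every $C^k$ norm in the coordinates $\zeta$, uniformly for small $t$. Then, over each compact subset of $W$ and for every $k$,
\[
\|\omega_t+\ddc\phi_t-\ddc(\phi_0\circ\Log_t)\|_{C^k}\leq C_k\,|\log|t||^{-\alpha}.
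\]
\end{corollary}

Bounds of this kind on an open set of full measure are what Li derives from the comparison property~\cite{Li23,Li26}. Theorems~\ref{thm:rate} and~\ref{thm:uniform} do not use that property. We do not expect our exponents to be optimal, and we do not treat non-maximal degenerations.

As in Li's work, we compare the complex and non-Archimedean variational problems through Fubini--Study functions and conclude by stability. To get a rate, the level $m$ must grow like a power of $s$, and the difficulty is then Diophantine. The comparison is controlled by a determinant of size about $m^n$. Its leading coefficient in $t$ could be arbitrarily small if the degeneration were very close to a special one. Invariance of log plurigenera shows that there are no such special degenerations. Harnack's inequality then moves the question to a degeneration defined over a number field, where Liouville's inequality applies.

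\subsection*{Organization of the paper}
Section~\ref{sect:prelim} collects the local estimates and the results from complex and non-Archimedean pluripotential theory that we need. In Section~\ref{sect:bases} we bound the determinant and construct the bases. Section~\ref{sect:rate} contains the stability estimates and the proofs of the main results.

\section{Preliminaries}\label{sect:prelim}

We take $\ddc=\frac i\pi\partial\bar\partial$. Constants $C$ depend on the degeneration, and on a bound $M$ when one is specified, but never on $t$ or $m$. The integer $m$ is always large, and $N=\dim H^0(X_t,mL)\leq Cm^n$.

\subsection{Charts and monomial bases}\label{sect:charts}

Let $\bar S$ be the smooth compactification of $S$, and put $P=\bar S\setminus S$. Let $\bar\cX$ be a resolution of the closure of $\cX$ in $\PP^r\times\bar S$ which is an isomorphism over $S$. All our data, including $\Omega$, the $F_i$ and the coordinates $z$, are defined over a finitely generated $\bar\Q$-algebra. Hence our degeneration is the member at a point $b_0\in B(\C)$ of a family over a smooth affine $\bar\Q$-variety $B$. After shrinking $B$, the total space $\bar\cX_B$ is smooth and projective over $B$, and $\sum F_i$ has simple normal crossings over $B$. Moreover, all members have the properties listed in the introduction, with the same $c_i$.

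We multiply all coordinates $z_i$ by a large integer $R$, and $t$ by $R^{n+1}$. This changes $s$ by a constant, which does not affect our statements. We may then assume that the charts contain disjoint closed polydiscs of radius $2$, for all $b$ in a ball $B'$ around $b_0$. On each polydisc we trivialize $L$ by a homogeneous coordinate.

\begin{lemma}\label{lem:monomials}
If $R$ is large and $B'$ is small, then for all large $m$ there are monomials $e_1,\dots,e_N$ of degree $m$ which form a basis of $H^0(X_{t,b},mL)$ for all $|t|\leq1$ and $b\in B'$. Moreover, for $0<|t|\leq 1$ there is a constant $C_t$, independent of $m$, such that
\begin{equation}\label{eq:detref}
\sup_{X_t^N}|\det(e_i(x_j))|_h\geq (C_tC^m)^{-N}.
\end{equation}
\end{lemma}

\begin{proof}
Take a Gr\"obner basis $(G_l)$ of the ideal of $\cX_0$, truncated in a large degree, and let the $e_i$ be the standard monomials. Each $G_l$ extends to a holomorphic family of forms $G_l(t,b)$ vanishing on $X_{t,b}$. Choose positive weights $\varpi$ for which the leading monomial of each $G_l$ is its only monomial of maximal weight. Put $\|\sum a_\nu Z^\nu\|=\sum|a_\nu|\lambda^{\varpi\cdot\nu}$. If $\lambda$ is large and $(t,b)$ is near $(0,b_0)$, the leading term of $G_l(t,b)$ has at least twice the norm of the remaining terms. Repeated division therefore converges. It reduces any form $G$ of degree $m$, on $X_{t,b}$, to a combination of the $e_i$ of norm at most $\|G\|$. So the $e_i$ span, and they are a basis by counting dimensions.

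By \cite[Appendix A]{Bost}, a section $\sigma=\sum a_ie_i$ on $X_t$ extends to a form $G$ with $\sup_{\PP^r}|G|_h\leq C_te^m\sup_{X_t}|\sigma|_h$. It follows that $\max|a_i|\leq C_tC^m\sup_{X_t}|\sigma|_h$. As a function of $x_k$, the $k$-th principal minor of $(e_i(x_j))$ is a section whose $e_k$-coefficient is the previous minor. Induction on $k$ gives \eqref{eq:detref}.
\end{proof}

In the chart at $p$, a section $\sigma\in H^0(X_K,mL)$ has a unique expansion
\[
\sigma=\sum_\beta \ell_{p,\beta}(\sigma)\,z^\beta,\qquad \beta\in\Z_{\geq0}^{n+1},\quad \min_i\beta_i=0,
\]
where the $\ell_{p,\beta}$ are $K$-linear forms. On $X_t$ this is the Laurent expansion. Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|\ell_{p,\beta}(e_i)(t,b)|\leq C^m2^{-|\beta|}\qquad(|t|\leq1,\ b\in B').
\end{equation}
A point $y\in\Delta_p$ is identified with the valuation
\[
v_y(\sigma)=\min_\beta\big(\ord\ell_{p,\beta}(\sigma)+\langle\beta,y\rangle\big).
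\]
For $\sigma=\sum a_ie_i$ we put $\ord\sigma=\min\ord a_i$. Suppose that the $a_i$ are holomorphic on $0<|t|\leq1$, meromorphic at $0$, and bounded by $H$ on $|t|=1$. Then the Schwarz lemma and \eqref{eq:cauchy} yield
\begin{equation}\label{eq:schwarz}
|\sigma|_h\leq NH|t|^{\ord\sigma}\ \text{ on }X_t,\qquad
|\sigma|_h\leq NHC^m|t|^{v_y(\sigma)}\ \text{ on }\Log_t^{-1}(y).
\end{equation}

\subsection{Volume forms and torus averages}

Near $p$ we have $\Omega\wedge dt/t=g_p\prod dz_i/z_i$ with $g_p$ nowhere zero. The measure $\mu_0$ is Lebesgue measure on $\Delta_p$ with weight proportional to $|g_p(0)|^2$. Let $\nu_t$ be the torus-invariant measure on $U_t$ with $(\Log_t)_*\nu_t=\mu_0$. Then
\begin{equation}\label{eq:measures}
\|\mu_t-\nu_t\|_{\rm TV}\leq C/s,\qquad C^{-1}\nu_t\leq\mu_t\leq C|t|^{-2n}\omega^n .
\end{equation}
Indeed, the mass of $i^{n^2}\Omega_t\wedge\overline\Omega_t$ is of order $s^n$. Replacing $g_p$ by $g_p(0)$ changes it by $O(s^{n-1})$ in total variation. A chart meeting at most $n$ components with $c_i=0$ also contributes $O(s^{n-1})$. The pointwise bounds follow from the local form of $\Omega$, since local equations of the $F_i$ are bounded below by a multiple of $|t|$ on $X_t$.

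For $u\in\PSH(X_t,\omega_t)$, let $\bar u(y)$ be the average of $u+\chi_p/s$ over the torus $\Log_t^{-1}(y)$. This is a convex function on the interior of $\Delta_p$. We write $\Delta^\rho=\{y\in\Delta:\min y_i\geq\rho\}$, and we let $T_t(y)$ be the preimage under $\Log_t$ of the ball of radius $1/s$ around $y$.

\begin{lemma}\label{lem:average}
If $|u|\leq M$, $y\in\Delta^{1/m}$ and $s\geq m^4$, then $u\leq\bar u(y)+C/m$ on $T_t(y)$.
\end{lemma}

\begin{proof}
Consider an annulus $e^{-\Lambda}\leq|z|\leq e^{\Lambda}$. The harmonic measure of a point of the middle circle has density $1+O(1/\Lambda)$ with respect to the average of the two normalized boundary measures. Apply this in each of $z_1,\dots,z_n$, with $\Lambda=\sqrt s$. On $T_t(y)$ we obtain $u\leq\bar u(y')+C/\sqrt s$ for some $y'$ with $|y'-y|\leq C/\sqrt s$. Since $\bar u$ is convex and bounded, it is $Cm$-Lipschitz on $\Delta^{1/2m}$.
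\end{proof}

\subsection{Non-Archimedean potentials}

Psh functions on $X^{\rm an}$ are taken relative to the model metric of $(\cX,L)$. Continuous psh functions are the uniform limits of the functions $\psi_0$ in~\eqref{eq:FS}. We denote by $E_t$ and $E_0$ the Monge--Amp\`ere energies, normalized so that a constant $c$ has energy $c$. They are increasing. For $t\neq0$, the potential $\phi_t$ maximizes $F_t(u)=E_t(u)-\int u\,d\mu_t$.

\begin{theorem}\label{thm:NA}
The following statements hold.
\begin{enumerate}
\item[(i)] \cite[\S6]{BFJ16} Continuous psh functions are $C$-Lipschitz on each $\Delta_p$. For nonzero $\sigma\in H^0(X_K,mL)$ and $y\in\Delta$, we have $0\leq v_y(\sigma)-\ord\sigma\leq Cm$.
\item[(ii)] \cite{BFJ15} Every continuous psh function $\psi_0$ satisfies $E_0(\psi_0)-\int\psi_0\,d\mu_0\leq E_0(\phi_0)$. If $\psi_0\leq\phi_0$ on $\Delta$, then $\psi_0\leq\phi_0$ on $X^{\rm an}$.
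\item[(iii)] \cite{BE} Let $(\eta_i)$ be an orthogonal basis of $H^0(X_K,mL)$ for the sup norm of $m\phi_0$, with transition matrix $(\eta/e)$. Then, as $m\to\infty$,
\[
\sum_i\inf_{v\in X^{\rm an}}\big(v(\eta_i)+m\phi_0(v)\big)-\ord\det(\eta/e)=mN\big(E_0(\phi_0)+o(1)\big).
\]
\item[(iv)] \cite{Mor,Fav} If the sections in \eqref{eq:FS} converge near $t=0$ and have no common zero on $X_K$, then $E_t(\psi_t)\to E_0(\psi_0)$ as $t\to0$. The current $\pi_*\omega^{n+1}$ has a continuous potential on $|t|\leq1$.
\end{enumerate}
\end{theorem}

An inequality between two Fubini--Study functions that holds on $X_t$ for all small $t$ also holds on $X^{\rm an}$. To see this at a divisorial valuation, let $t\to0$ along a general curve transverse to the divisor. Such valuations are dense.

\subsection{Uniform estimates on the fibers}

The next result combines Li's uniform Skoda inequality~\cite{Li24} with Ko{\l}odziej's estimate in the form of \cite[Theorem A]{DGG}.

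\begin{theorem}\label{thm:skoda}
There are $a,C>0$ such that $\int e^{-a(u-\sup u)}d\mu_t\leq C$ for all small $t\neq0$ and all $u\in\PSH(X_t,\omega_t)$. If $f\mu_t$ is a probability measure with $\|f\|_{L^2(\mu_t)}\leq2$, then $\MA_t(w)=f\mu_t$ has a solution with $-C\leq w\leq0$. In particular, $|\phi_t|\leq C$.
\end{theorem}

\begin{lemma}\label{lem:OT}
Let $u\in\PSH(X_t,\omega_t)$ satisfy $|u|\leq M$, and let $x\in X_t$. There is $\sigma\in H^0(X_t,mL)$ such that
\[
\int_{X_t}|\sigma|_h^2e^{-2msu}\,d\mu_t\leq1,\qquad |\sigma(x)|_h\geq e^{msu(x)-Cs}.
\]
\end{lemma}

\begin{proof}
Choose linear forms $\lambda_1,\dots,\lambda_n$ of norm at most $1$ which cut out a reduced finite set $\Sigma\ni x$ in $X_t$, with $|d\lambda_1\wedge\dots\wedge d\lambda_n|\geq1/2$ at $x$. The weight $\varphi=(m-n-1)su$ on $mL$ has curvature at least $(n+1)\omega$. By the Ohsawa--Takegoshi--Manivel theorem \cite[Theorem 4.1]{Dem}, any values on $\Sigma$ extend to a section with
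\[
\int_{X_t}|\sigma|_h^2e^{-2\varphi}\,i^{n^2}\Omega_t\wedge\overline\Omega_t\leq C_n\sum_{\Sigma}\frac{|\sigma|_h^2\,e^{-2\varphi}\,|\Omega_t|^2}{|d\lambda_1\wedge\dots\wedge d\lambda_n|^2}.
\]
Prescribe a nonzero value at $x$ and zero at the other points. Then use \eqref{eq:measures} and $|\varphi-msu|\leq Cs$.
\end{proof}

\section{Effective bases of sections}\label{sect:bases}

Fix $M>0$. A \emph{weight system of level $m$} is a nonempty finite family $(y_j,f_j)$ with $y_j\in\Delta^{1/m}$ and $|f_j|\leq M$. We require that $1$, the numbers $f_j$ and the coordinates $y_{j,1},\dots,y_{j,n}$ of all the $y_j$ be linearly independent over $\Q$. This can always be arranged by a small perturbation.

\begin{theorem}\label{thm:basis}
For every weight system of level $m$ there are numbers $w_a$ and a basis $(\eta_a)$ of $H^0(X_K,mL)$, holomorphic over $0<|t|\leq1$ and bounded by $e^{CmN}$ over $|t|=1$, such that $\psi_0(y_j)\leq f_j$ for all $j$. Moreover, whenever $s\geq m^{n+3}$:
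\begin{enumerate}
\item[(a)] if $u\in\PSH(X_t,\omega_t)$, $|u|\leq M$ and $u\leq f_j$ on $T_t(y_j)$ for all $j$, then $u\leq\psi_t+C/m$ on $X_t$;
\item[(b)] $|\psi_t|\leq C$ on $X_t$, and $\psi_t\leq\psi_0\circ\Log_t+C/m$ on $U_t$;
\item[(c)] $E_t(\psi_t)\leq E_0(\psi_0)+C/m$.
\end{enumerate}
The constant $C$ and the lower bound on $m$ depend only on $M$ and on the degeneration.
\end{theorem}

We use indices $a=(j,\beta)$. If $y_j\in\Delta_p$, we put
\[
\ell_a=\ell_{p,\beta},\qquad w_a=\langle\beta,y_j\rangle+mf_j\geq|\beta|/m-Mm .
\]
The numbers $w_a$ are distinct modulo $\Z$, and only finitely many lie below any given bound. For a nonzero section $\sigma$ we set
\[
\cN(\sigma)=\min_j\big(v_{y_j}(\sigma)+mf_j\big)=\min_a\big(\ord\ell_a(\sigma)+w_a\big).
\]
For a set $I$ of $N$ indices we write $d_I=\det(\ell_a(e_i))_{a\in I,\,i\leq N}$ and $w_I=\sum_{a\in I}w_a$. These definitions make sense for every member $b\in B'$. By \eqref{eq:cauchy}, $d_I(t,b)$ is holomorphic and $|d_I|\leq e^{CmN}$ for $|t|\leq1$. The forms $\ell_a$ separate sections, so some $d_I$ is nonzero and we can define
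\[
\cV(b)=\min_I\big(\ord d_I(\cdot,b)+w_I\big).
\]

\begin{lemma}\label{lem:lagrange}
For each $b\in B'$ the minimum is attained by a unique set $I$. The basis $(\theta_a)_{a\in I}$ dual to $(\ell_a)_{a\in I}$ satisfies $\cN(\theta_a)=w_a$. Moreover,
\begin{equation}\label{eq:max}
\cV(b)=\max_\eta\Big(\sum_i\cN(\eta_i)-\ord\det(\eta/e)\Big),
\end{equation}
where $\eta$ runs over all bases. The maximum is attained by a basis whose coefficients are polynomials in $t$.
\end{lemma}

\begin{proof}
Let $I$ be a minimizer and $a\in I$. For $a'\notin I$, Cramer's rule gives $\ell_{a'}(\theta_a)=\pm d_{I'}/d_I$, where $I'$ is obtained from $I$ by replacing $a$ with $a'$. Hence $\ord\ell_{a'}(\theta_a)+w_{a'}\geq w_a$. The inequality is strict, since $w_{a'}-w_a\notin\Z$. This shows that $\cN(\theta_a)=w_a$.

For any $J\neq I$, expanding $d_J/d_I=\pm\det(\ell_{a'}(\theta_a))_{a'\in J,\,a\in I}$ now gives $\ord d_J+w_J>\ord d_I+w_I$. So $I$ is unique. Expanding $\det(\ell_a(\eta_i))_{a\in I}=d_I\det(\eta/e)$ gives the inequality $\geq$ in \eqref{eq:max}, with equality for $\eta=\theta$. Multiplying $\theta$ by a power of $t$ and truncating at a high order does not change the right-hand side.
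\end{proof}

The next lemma is where we use that the $v_y$ are log canonical places of a Calabi--Yau degeneration.

\begin{lemma}\label{lem:extension}
Let $b_1\in B'$, and let $\sigma\neq0$ be a section of $mL$ on the member $b_1$ whose coefficients are polynomials in $t$. There is a family $\sigma_b=\sum a_i(t,b)e_i$, holomorphic in $b$ near $b_1$ and with at most a pole along $t=0$, such that $\sigma_{b_1}=\sigma$ and $\cN(\sigma_b)\geq\cN(\sigma)$.
\end{lemma}

\begin{proof}
By genericity of $y_j$, the function $y\mapsto v_y(\sigma)$ is affine on a small rational simplex around $y_j$. For any section, $y\mapsto v_y$ is concave. It is therefore enough to achieve $v_y(\sigma_b)\geq v_y(\sigma)$ at finitely many rational interior points $y$ of $\Delta$.

Let $Y\to\bar\cX_B$ be a sequence of blow-ups along strata of $\sum F_i$ which extracts the divisors $E_y$ defined by these points. Let $Y_0=\sum b_FF$ be the fiber over $t=0$. These blow-ups are log crepant, so
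\[
K_{Y/B}+\sum F\sim\sum c_FF+\Gamma,\qquad c_{E_y}=0,
\]
where $\Gamma$ is supported over $P$. Put $a_F=\ord_F\sigma\geq0$, and choose an integer $l>\max(a_F+b_F)$. Choose $q$ so large that $mL+qP+Y_0$ is free and relatively big over $B$, and that the poles of $\sigma$ over $P$ are bounded by $l\Gamma+qP$. For a general member $H$ of this linear system, set
\[
D=\sum_F\Big(1-\frac{a_F+b_F}{l}\Big)F+\frac1lH .
\]
By Bertini's theorem, $(Y,D)$ has simple normal crossings over a Zariski neighborhood of $b_1$. It is klt, $D$ is relatively big, $lD$ is integral, and
\[
l(K_{Y/B}+D)\sim mL+\sum_F(lc_F-a_F)F+l\Gamma+qP .
\]
For a pair with these properties, $h^0(Y_b,l(K_{Y_b}+D_b))$ is independent of $b$, by the invariance of log plurigenera \cite[Theorem 1.8(1)]{HMX}. Now $\sigma$ is a section of this line bundle on $Y_{b_1}$. By Grauert's theorem it extends over a neighborhood of $b_1$. The extension is a rational section of $mL$, regular over $S\setminus\{0\}$, and it vanishes to order at least $a_{E_y}$ along $E_y$.
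\end{proof}

\begin{proposition}\label{prop:det}
Let $I$ be the minimizer for $b_0$. Write $d_I(t,b_0)=t^oc(t)$ with $c(0)\neq0$. Then $|c(t)|\geq e^{-Cm^2N}$ whenever $s\geq m^{n+3}$.
\end{proposition}

\begin{proof}
We first bound the orders involved. Theorem~\ref{thm:NA}(i) and Lemma~\ref{lem:lagrange} give
\begin{equation}\label{eq:ordtheta}
\ord\theta_a\geq w_a-Cm .
\end{equation}
Since $\det(\theta/e)=\pm1/d_I$, it follows that $o+w_I\leq CmN$. The lower bound on $w_a$ then gives
\begin{equation}\label{eq:orders}
0\leq o\leq CmN,\qquad \sum_{(j,\beta)\in I}|\beta|\leq Cm^2N .
\end{equation}

Next we show that the leading coefficient does not vanish on $B'$. Fix $b_1\in B'$. The order in $t$ of a holomorphic family of Laurent series with bounded pole is upper semicontinuous in $b$. Hence $\cV(b)\leq\cV(b_1)$ for $b$ near $b_1$. Conversely, take a basis with polynomial coefficients which attains the maximum in \eqref{eq:max} at $b_1$, and extend it by Lemma~\ref{lem:extension}. The values of $\cN$ do not decrease and the order of the determinant does not increase. So $\cV(b)\geq\cV(b_1)$ for $b$ near $b_1$. The minimizer at $b_1$ therefore remains a minimizer nearby, and its determinant keeps the same order. By uniqueness of the minimizer and connectedness of $B'$, we conclude that
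\[
d_I(t,b)=t^oc(t,b),\qquad c(0,b)\neq0\quad\text{for all }b\in B'.
\]
The maximum principle gives $|c(t,b)|\leq e^{CmN}$ for $|t|\leq1$.

Fix once and for all a point $b_*\in B'\cap B(\bar\Q)$. The member $b_*$ and its charts are defined over a number field $k$. In these charts, the affine coordinates of $\PP^r$ are algebraic power series in $z$. By Eisenstein's theorem, and because all conjugate series converge, there is an integer $Q$ with the following property. The coefficient of $z^\nu$ in any monomial of degree $m$ becomes an algebraic integer after multiplication by $Q^{m+|\nu|}$, and its conjugates are bounded by $Q^{m+|\nu|}$.

The number $c(0,b_*)\in k$ is a signed sum of at most $N!\,2^{o+N}$ products of $N$ such coefficients. In each product the exponents $|\nu|$ add up to $(n+1)o+\sum|\beta|$. By \eqref{eq:orders}, $c(0,b_*)$ has a denominator, and all its conjugates, bounded by $e^{Cm^2N}$. It is nonzero, so taking the norm to $\Q$ gives
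\[
|c(0,b_*)|\geq e^{-Cm^2N}.
\]

The function $CmN-\log|c(0,b)|$ is nonnegative and harmonic on $B'$. Harnack's inequality gives $|c(0,b_0)|\geq e^{-Cm^2N}$. Finally, $|c(t,b_0)-c(0,b_0)|\leq2e^{CmN}|t|$. When $s\geq m^{n+3}$ and $m$ is large, this is at most $\frac12|c(0,b_0)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
For $a\in I$ put $\eta_a=c(t)\theta_a$. Its coefficients are $t^{-o}$ times minors of $(\ell_a(e_i))$, up to sign. So they are holomorphic on $0<|t|\leq1$ and bounded by $e^{CmN}$ on $|t|=1$. Since $c$ is a unit, $\cN(\eta_a)=w_a$. This gives $\psi_0(y_j)\leq f_j$ for all $j$.

(a) Let $x\in X_t$, and let $\sigma$ be given by Lemma~\ref{lem:OT}. Take $a=(j,\beta)$. We have $\nu_t(T_t(y_j))\geq C^{-1}s^{-n}$. By Jensen's inequality, the $\nu_t$-average of $|z^\beta|^2$ on $T_t(y_j)$ is at least $e^{-2s\langle\beta,y_j\rangle}$. Parseval's identity, \eqref{eq:measures} and the bound $u\leq f_j$ give
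\[
|\ell_a(\sigma)|\leq C^ms^{n/2}e^{sw_a}.
\]
Since $c(t)\neq0$, we have $\sigma=c(t)^{-1}\sum_{a\in I}\ell_a(\sigma)\eta_a$ on $X_t$. Proposition~\ref{prop:det} now yields
\[
msu(x)-Cs\leq\log|\sigma(x)|_h\leq ms\,\psi_t(x)+Cm^2N+n\log s .
\]
Dividing by $ms$ proves (a).

(b) Applying (a) to $u=-M$ gives $\psi_t\geq-C$. The first estimate in \eqref{eq:schwarz}, with \eqref{eq:ordtheta}, gives $\psi_t\leq C$. The second gives $\psi_t\leq\psi_0\circ\Log_t+CN/s$.

(c) Choose $C_1$ such that $\psi_t\geq-C_1$ for $s\geq m^{n+3}$. The function
\[
\Psi=\max\Big(\frac1m\max_a\big(\log|\eta_a|_h+sw_a\big),\,-C_1s\Big)
\]
is continuous and $\omega$-psh on the total space over $0<|t|\leq1$. Let $G(t)$ be its energy on $(X_t,\omega)$. Then $G(t)=sE_t(\psi_t)$ for $s\geq m^{n+3}$, and $G\leq CN$ on $|t|=1$. Moreover, $\ddc G$ is a fixed positive multiple of $\pi_*\big((\omega+\ddc\Psi)^{n+1}-\omega^{n+1}\big)$; see \cite[\S6]{BBGZ}. By Theorem~\ref{thm:NA}(iv), $G$ is subharmonic up to a fixed bounded function, and $G(t)/s\to E_0(\psi_0)$. The maximum principle on the punctured disc gives $G(t)\leq sE_0(\psi_0)+CN$, which proves (c).
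\end{proof}

\section{Stability and rate of convergence}\label{sect:rate}

We need two stability estimates with constants independent of $t$. The first is a uniform version of the $L^\infty$--$L^1$ estimate of \cite{GZ}. We prove it with an auxiliary equation and the domination principle, as in \cite{GLZ} and \cite[Theorem 3.1]{DZZ}. The second follows B{\l}ocki's integration by parts \cite{Blo}; see also \cite{BBGZ}.

\begin{proposition}\label{prop:stab}
Let $u\in\PSH(X_t,\omega_t)$ satisfy $|u|\leq M$, and put $g=u-\phi_t$. Then
\begin{align}
\sup_{X_t}g&\leq C\,\|g_+\|_{L^1(\mu_t)}^{1/(2n+1)},\label{eq:stab1}\\
\Big\|g-\int g\,d\mu_t\Big\|_{L^1(\mu_t)}&\leq C\,\big(F_t(\phi_t)-F_t(u)\big)^{2^{-n}}.\label{eq:stab2}
\end{align}
\end{proposition}

\begin{proof}
Put $\varepsilon=\|g_+\|_{L^1(\mu_t)}^{1/(2n+1)}$, $A=\{g>\varepsilon\}$ and $\kappa=\mu_t(A)\leq\varepsilon^{2n}$. If $\kappa=0$, the domination principle gives $g\leq\varepsilon$. Otherwise let $\delta=(2\sqrt\kappa)^{1/n}\leq2\varepsilon$. We may assume $\delta\leq1$, since $g$ is bounded. By Theorem~\ref{thm:skoda} there is $w$ with $-C\leq w\leq0$ and
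\[
\MA_t(w)=\big(\kappa^{-1/2}\mathbf 1_A+1-\kappa^{1/2}\big)\mu_t .
\]
Put $u'=(1-\delta)u+\delta w-\delta M-\varepsilon$. Then $\{\phi_t<u'\}\subset A$, and on $A$ we have $\MA_t(u')\geq\delta^n\MA_t(w)\geq2\mu_t$. The comparison principle gives $\mu_t(\phi_t<u')=0$. Hence $u'\leq\phi_t$ by the domination principle, and \eqref{eq:stab1} follows.

For \eqref{eq:stab2}, we write $\omega_v=\omega_t+\ddc v$ and divide all integrals by $\int\omega_t^n$. Integration by parts gives
\[
J:=\sum_{k=0}^{n-1}\int dg\wedge d^cg\wedge\omega_u^k\wedge\omega_{\phi_t}^{n-1-k}\leq(n+1)\big(F_t(\phi_t)-F_t(u)\big).
\]
Let $v=(u+\phi_t)/2$, and let $w$ be $\omega_t$-psh with $|w|\leq C$. Put $a_k=\int dg\wedge d^cg\wedge\omega_w^k\wedge\omega_v^{n-1-k}$. Then $a_0\leq J$, and all $a_k$ are at most $C$. Another integration by parts gives
\[
|a_{k+1}-a_k|=\Big|\int dg\wedge d^c(w-v)\wedge(\omega_u-\omega_{\phi_t})\wedge\omega_w^k\wedge\omega_v^{n-2-k}\Big|\leq C\sqrt{a_k}.
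\]
Here we used the Cauchy--Schwarz inequality and $\omega_u,\omega_{\phi_t}\leq2\omega_v$. Thus $a_k\leq CJ^{2^{1-n}}$ for all $k\leq n-1$. In the same way,
\[
\Big|\int g\,\big(\MA_t(w)-\mu_t\big)\Big|\leq C\sum_k\sqrt{a_k}\leq CJ^{2^{-n}}.
\]
Let $f$ be the sign of $g-\int g\,d\mu_t$. By Theorem~\ref{thm:skoda} we can take $w$ with $\MA_t(w)=\big(1+\frac12(f-\int f\,d\mu_t)\big)\mu_t$. The left-hand side is then half the norm in \eqref{eq:stab2}.
\end{proof}

We now compare the two variational problems. The first inequality does not use Section~\ref{sect:bases}.

\begin{proposition}\label{prop:lower}
For all small $t\neq0$ there is $u_t\in\PSH(X_t,\omega_t)$ with $|u_t|\leq C$, such that
\[
u_t\leq\phi_0\circ\Log_t\ \text{ on }U_t,\qquad E_t(u_t)\geq E_0(\phi_0)-C/s .
\]
\end{proposition}

\begin{proof}
Let $u_t$ be the upper semicontinuous regularization of the supremum of all $\omega_t$-psh functions lying below $\phi_0\circ\Log_t$ on $\overline U_t$. It is bounded below by $\min\phi_0$, and bounded above by Theorem~\ref{thm:skoda}. Put $D=\det(e_i(x_j))$. The theorem of Berman and Boucksom on transfinite diameters \cite[Corollary A]{BB} states that
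\begin{equation}\label{eq:BB}
sE_t(u_t)=\lim_{m\to\infty}\frac1{mN}\log\frac{\sup_{X_t^N}|D|_h}{\sup_{\overline U_t^N}|D|_h\,e^{-ms\sum_j\phi_0(\Log_tx_j)}} .
\end{equation}

Let $x_j\in\overline U_t$ lie in the chart at $p_j$, and put $y_j=\Log_tx_j$. We expand
\[
D=\sum_{\beta_1,\dots,\beta_N}d_\beta(t)\prod_jz(x_j)^{\beta_j},\qquad d_\beta=\det\big(\ell_{p_j,\beta_j}(e_i)\big).
\]
By \eqref{eq:cauchy} and the Schwarz lemma, $|d_\beta(t)|\leq e^{CmN}2^{-\sum|\beta_j|}|t|^{\ord d_\beta}$. Now compute $d_\beta$ in the basis of Theorem~\ref{thm:NA}(iii). Since $\ord\ell_{p_j,\beta_j}(\eta_i)+\langle\beta_j,y_j\rangle\geq v_{y_j}(\eta_i)$, we find
\[
\ord d_\beta+\sum_j\big(\langle\beta_j,y_j\rangle+m\phi_0(y_j)\big)\geq mN\big(E_0(\phi_0)+o(1)\big),
\]
uniformly in $\beta$ and in the $y_j$. So the denominator in \eqref{eq:BB} is at most $\exp\big(CmN-smN(E_0(\phi_0)+o(1))\big)$. By \eqref{eq:detref}, the numerator is at least $(C_tC^m)^{-N}$. Letting $m\to\infty$ gives $sE_t(u_t)\geq sE_0(\phi_0)-C$.
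\end{proof}

\begin{proposition}\label{prop:upperE}
For all small $t\neq0$, we have $E_t(\phi_t)\leq E_0(\phi_0)+Cs^{-1/(2n+6)}$.
\end{proposition}

\begin{proof}
Let $m=\lfloor s^{1/(n+3)}\rfloor$. Choose a weight system of level $m$ whose points are $C/m$-dense in $\Delta$ and whose weights satisfy
\[
0\leq f_j-\sup_{T_t(y_j)}\phi_t\leq1/m .
\]
The weights are bounded independently of $t$, by Theorem~\ref{thm:skoda}. Parts (a) and (c) of Theorem~\ref{thm:basis}, and then Theorem~\ref{thm:NA}(ii), give
\[
E_t(\phi_t)\leq E_t(\psi_t)+\frac Cm\leq E_0(\psi_0)+\frac Cm\leq E_0(\phi_0)+\int\psi_0\,d\mu_0+\frac Cm .
\]

It remains to bound the integral. Lemma~\ref{lem:average} gives $\psi_0(y_j)\leq\bar\phi_t(y_j)+C/m$. Put $\rho=m^{-1/2}$. The function $\psi_0$ is $C$-Lipschitz, and $\bar\phi_t$ is $C/\rho$-Lipschitz on $\Delta^{\rho/2}$. So $\psi_0\leq\bar\phi_t+C\rho$ on $\Delta^\rho$. The rest of $\Delta$ has measure at most $C\rho$, and $\psi_0-\bar\phi_t\leq C$ there. Finally, \eqref{eq:measures} and the normalization of $\phi_t$ give $\int\bar\phi_t\,d\mu_0=O(1/s)$. Hence $\int\psi_0\,d\mu_0\leq Cm^{-1/2}$.
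\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}, estimate \eqref{eq:L1}]
Put $\varepsilon=s^{-1/(2n+6)}$, so that $\varepsilon^{2^{-n}}=s^{-\gamma}$. Let $u_t$ be given by Proposition~\ref{prop:lower}. By \eqref{eq:measures} and the normalization of $\phi_0$, we have $\int u_t\,d\mu_t\leq C/s$. Propositions~\ref{prop:lower} and~\ref{prop:upperE} give $E_t(\phi_t)-E_t(u_t)\leq C\varepsilon$. Therefore
\[
0\leq F_t(\phi_t)-F_t(u_t)=E_t(\phi_t)-E_t(u_t)+\int u_t\,d\mu_t\leq C\varepsilon .
\]
In particular $|\int u_t\,d\mu_t|\leq C\varepsilon$. Now \eqref{eq:stab2} yields $\|u_t-\phi_t\|_{L^1(\mu_t)}\leq Cs^{-\gamma}$. The function $\phi_0\circ\Log_t-u_t$ is nonnegative on $U_t$, and its integral there is at most $C\varepsilon$. This proves \eqref{eq:L1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform} and of estimate \eqref{eq:upper}]
Choose a weight system of level $m$ whose points are $C/m$-dense in $\Delta$, with $0\leq f_j-\phi_0(y_j)\leq1/m$. It does not depend on $t$. Let $\psi$ be given by Theorem~\ref{thm:basis}.

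We begin on $X^{\rm an}$. Since $\psi_0(y_j)\leq f_j$, the Lipschitz bound gives $\psi_0\leq\phi_0+C/m$ on $\Delta$. By Theorem~\ref{thm:NA}(ii), this holds everywhere.

For the reverse inequality, take a Fubini--Study function $\xi$ with $|\xi_0-\phi_0|\leq1/m$. We may assume that its sections have Laurent polynomial coefficients. Taking a maximum with a constant, we may also assume $\xi_t\geq\min\phi_0-1$. By \eqref{eq:schwarz}, for all sufficiently small $t$ we have $\xi_t\leq C$ on $X_t$ and $\xi_t\leq f_j+C/m$ on $T_t(y_j)$. Theorem~\ref{thm:basis}(a) gives $\xi_t\leq\psi_t+C/m$. Letting $t\to0$, we get $\phi_0\leq\psi_0+C/m$.

Now assume $s\geq m^{1/\alpha}$, so that $s^{-\gamma}\leq m^{-2n-1}$. By \eqref{eq:L1} and \eqref{eq:measures}, $\|\bar\phi_t-\phi_0\|_{L^1(\mu_0)}\leq Cm^{-2n-1}$. The convex function $\bar\phi_t$ is at most its mean on a ball around $y_j$ of radius comparable to $1/m$. Hence $\bar\phi_t(y_j)\leq\phi_0(y_j)+C/m$. Lemma~\ref{lem:average} then gives $\phi_t\leq f_j+C/m$ on $T_t(y_j)$. Applying Theorem~\ref{thm:basis}(a) to $\phi_t-C/m$, we obtain
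\begin{equation}\label{eq:a}
\phi_t\leq\psi_t+C/m\quad\text{on }X_t .
\end{equation}
On the other hand, Theorem~\ref{thm:basis}(b) gives
\begin{equation}\label{eq:b}
\psi_t\leq\phi_0\circ\Log_t+C_2/m\quad\text{on }U_t
\end{equation}
for a constant $C_2$. With \eqref{eq:L1} and $\mu_t(X_t\setminus U_t)\leq C/s$, this implies
\[
\|(\psi_t-C_2/m-\phi_t)_+\|_{L^1(\mu_t)}\leq Cm^{-2n-1}.
\]
By \eqref{eq:stab1}, $\psi_t\leq\phi_t+C/m$ on $X_t$. This proves Theorem~\ref{thm:uniform}. Estimate \eqref{eq:upper} follows from \eqref{eq:a} and \eqref{eq:b} with $m=\lfloor s^\alpha\rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
By \eqref{eq:L1} and the assumed bounds, $\phi_0$ is smooth on $W$. The functions $g_t=\phi_t+\chi_p/s-\phi_0\circ\Log_t$ are then locally bounded in every $C^l$ norm. They are periodic in ${\rm Im}\,\zeta$, with period $2\pi/s$. So \eqref{eq:L1} and \eqref{eq:measures} bound their $L^1$ norm on any fixed ball in the $\zeta$-space over $W$ by $Cs^{-\gamma}$. For $l$ large, interpolation gives
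\[
\|g_t\|_{C^{k+2}}\leq C_k\|g_t\|_{L^1}^{1/2}\|g_t\|_{C^l}^{1/2}\leq C_ks^{-\gamma/2}\leq C_ks^{-\alpha}.
\]
Since $\omega_t+\ddc\phi_t=\ddc(\phi_t+\chi_p/s)$, the corollary follows.
\end{proof}

\end{document}
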